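# Guarantees and Fundamental Limits for Almost-Linear-Size Spanners of Sparse Vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spanners are a standard tool for compressing graphs: every weighted graph on $n$ vertices has $O(n^{1+\varepsilon})$ edges that preserve all distances within a factor $O(1/\varepsilon)$. Equivalently, a few rows of the incidence matrix express all the others with coefficients of small $\ell_1$-norm. Two obstacles arise for matrices with $k\ge3$ nonzero entries per row: 1) they need not have short linear dependencies, and 2) they may be arbitrarily ill-conditioned. Existing constructions of almost-linear size therefore incur a stretch close to $\sqrt n$. In this work, we show that for every fixed $k$ and $\varepsilon$, every family of $k$-sparse vectors in $\mathbb R^n$ has a spanner of size $n^{1+\varepsilon}$ and stretch $\exp((\log\log n)^{O(1)})$, which can be found in randomized polynomial time. We also establish a fundamental limit for every $k\ge3$: the stretch must grow exponentially in $1/\varepsilon$, so that near-linear size and polylogarithmic stretch are incompatible. The upper bound follows from an exact identity that relates the least squares projector of a full model to those of its reduced models. We present applications to $\ell_\infty$ subspace embeddings, composable core-sets, and simplicial complexes.

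## I. Introduction

Replacing a large family of linear constraints by a small subfamily is a recurring task in network algorithms [1]–[3], online learning [4], [5], experimental design [6], numerical linear algebra [7], [8], and approximation theory [9]. A *spanner* is a subfamily that expresses every constraint as a linear combination whose coefficients have small $\ell_1$-norm. The bound on this norm is called the *stretch*.

Two extreme cases are well understood. For the edge vectors of a graph, size $O(n^{1+\varepsilon})$ is attainable with stretch $O(1/\varepsilon)$ [2]. For arbitrary vectors in $\mathbb R^n$, linear size is attainable with stretch $O(\sqrt n)$ [5], [7], and polynomial size cannot improve this by more than a logarithmic factor [8].

Between these extremes lie the vectors with at most $k$ nonzero entries, which include sparse regression designs and boundaries of simplices. It is natural to ask whether they behave like graphs or like arbitrary vectors. To our knowledge, this question was open already for $k=3$.

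The question poses two challenges. First, graph spanners are obtained by deleting edges from short cycles, whereas a large family of $3$-sparse vectors need not contain any short dependency. A good representation must then use many small coefficients. Secondly, the nonzero entries are arbitrary, so a representation that is accurate up to a small residual is of no use: the residual may itself be expensive to represent.

In this paper, we overcome both challenges by studying the least squares projector onto the column space of the matrix, whose rows are exact representations. We split the columns into $k$ groups and compare the *full* model with all the *reduced* models obtained by dropping groups. Their alternating sum satisfies an identity that involves only the reduced models and no matrix inverse. This allows an induction that is free of condition numbers.

Our contribution is a two-sided answer. For each fixed $k$, spanners of size $n^{1+o(1)}$ and stretch $n^{o(1)}$ always exist. For $k\ge3$, however, the stretch at size $n^{1+\varepsilon}$ is exponential in a power of $1/\varepsilon$ over a wide range of $\varepsilon$, in contrast with the linear dependence for graphs.

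Section II formulates the problem and reviews earlier work. Section III contains the main results, Section IV gives applications, and Section V concludes. The supporting propositions are proved in the appendices.

## II. Background and Problem Formulation

We write $[k]=\{1,\dots,k\}$ and use natural logarithms. The Euclidean and operator norms are denoted by $\|\cdot\|$, and the Schatten $r$-norm by $\|\cdot\|_{(r)}$. The entries of a matrix $M$ are $M(e,e')$. A vector is $k$-sparse if it has at most $k$ nonzero entries.

### A. Spanners of a Family of Vectors

**Definition 1 (Spanner).** A vector $a$ is *$t$-covered* by a family $\mathcal B$ if $a=\sum_{b\in\mathcal B}c_b\,b$ with $\sum_b|c_b|\le t$. A finite subfamily $\mathcal B\subseteq\mathcal A$ is a *$t$-spanner* of $\mathcal A$ if it $t$-covers every member of $\mathcal A$. A finite family is *$t$-separated* if no member is $t$-covered by the other members.

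By the separation theorem, $\mathcal B$ is a $t$-spanner if and only if

$$\sup_{a\in\mathcal A}|\langle a,x\rangle|\le t\max_{b\in\mathcal B}|\langle b,x\rangle|\qquad\text{for all }x\in\mathbb R^n.\tag{1}$$

For a graph with edge lengths $\ell_{uv}$, the vectors $(\mathbf 1_u-\mathbf 1_v)/\ell_{uv}$ recover the usual notion [1].

### B. Existing Results in the High-Dimensional Setting

Awerbuch and Kleinberg [4] showed that a basis of nearly maximal volume expresses every vector with bounded coefficients. Hazan et al. [5] and Woodruff and Yasuda [7] controlled the $\ell_2$-norm of the coefficients, and Indyk et al. [6] developed the related spectral spanners. Bhaskara et al. [8], who call our objects $\ell_1$-volumetric spanners, proved that stretch $\Omega(\sqrt{n/\log N})$ can be necessary in order to discard even one of $N$ vectors.

For $k$-sparse vectors, one can split the coordinates into blocks of size $b$ and apply the general bound to each $k$-tuple of blocks. This gives size $O_k(n^kb^{1-k})$ and stretch $O_k(\sqrt b)$, so almost-linear size costs stretch $n^{1/2-o(1)}$. The factor $n^k$ also appears in the sensitivity bounds for sparse rows in [10], [11]. Kelner et al. [12] studied a weaker covering notion relative to a fixed inner product and obtained size roughly $n^{k-1/2}$. For graphs, Schild et al. [13] bounded the $\ell_1$-norms of the rows of the projector on average.

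### C. Comparing the Full and Reduced Models

Let $A$ be a matrix with rows $(a_e)_{e\in E}$, whose columns are split into $k$ groups. Given weights $w\in[0,\infty)^E$ and $J\subseteq[k]$, let $V_J$ be the span of the columns of $\operatorname{diag}(w)A$ in the groups of $J$. Let $Q_J$ be the orthogonal projector onto $V_J$, with $Q_\emptyset=0$. Thus $\|y-Q_Jy\|^2$ is the prediction error of the model that uses only the groups in $J$. We define the *interaction operators*

$$\Delta_J:=\sum_{I\subseteq J}(-1)^{|J\setminus I|}Q_I,\qquad\text{so that}\qquad Q_J=\sum_{I\subseteq J}\Delta_I.\tag{2}$$

For instance, $y^\top\Delta_{\{1,2\}}y$ is the reduction in prediction error from adding group 2 to group 1, minus the reduction achieved by group 2 alone. Each $\Delta_J$ is symmetric, has range in $V_J$, and satisfies $\|\Delta_J\|\le2^k$.

Our key identity for these operators (Proposition A.1) is modeled on Faddeev's rearrangement of the three-body scattering equations [14]. We also adapt three known ideas: the link between small-set expansion and eigenvalue counts [15], the rescaling of rows to flatten leverage [16], [17], and Clarkson's sampling argument [18].

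## III. Theoretical Results

We first state our assumption and fix the parameters. We then prove the upper bound, and show that its exponential dependence on $1/\varepsilon$ cannot be avoided.

### A. Key Assumption and Its Implications

**Assumption 1.** The family $\mathcal A\subset\mathbb R^n$ is bounded and consists of $k$-sparse vectors, where $k\ge2$ and $n\ge\max\{k,16\}$.

We assign to each vector $k$ *designated* columns that contain its support. A family is *partite* if the columns are split into $k$ groups and every member has one designated column in each group. For nonempty $J\subseteq[k]$, two rows of a partite family are *$J$-adjacent* if they share a designated column in some group of $J$.

**Definition 2 (Cell structure).** A cell structure on a partite family $E$ consists of a partition $\mathcal P_J$ of $E$ and a number $m_J$ for each nonempty $J\subseteq[k]$, such that:

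1. $J$-adjacent rows lie in the same cell of $\mathcal P_J$, and the converse holds when $|J|=1$;
2. every cell of $\mathcal P_J$ has at most $m_J$ rows.

We set $G_J(e,e')=1/m_J$ if $e,e'$ lie in the same cell of $\mathcal P_J$, and $G_J(e,e')=0$ otherwise.

Every column in a group of $J$ is supported on one cell of $\mathcal P_J$. Hence $\Delta_J$ is block diagonal with respect to $\mathcal P_J$. Also, $G_J^2\le G_J$ entrywise.

Given $0<\varepsilon\le1$, we use the parameters

$$\gamma=\frac{\varepsilon}{2^{k+2}},\qquad \Lambda=\Big(\frac{4^{k+2}}{\gamma}\Big)^{1/\gamma},\qquad\Gamma=\Lambda^6,\qquad L=\Big\lceil\frac3\gamma\log\log (n^{k+1})\Big\rceil,$$

$$r_J=(16L)^{|J|-1},\qquad\rho_0=(2^{9k}\Gamma)^8,\qquad\tau=2^{k+1}\rho_0^{\,3^{k-1}(16L)^{k(k-1)/2}}.$$

Since $\log\rho_0=O_k(\varepsilon^{-2})$ and $k(k-1)/2+2\le k^2$, we have

$$\log\tau=O_k\big((\varepsilon^{-1}\log\log n)^{k^2}\big).\tag{3}$$

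Finally, we define the *score* of a row under the weights $w$ as

$$\rho_e(w):=\max_{J\ne\emptyset}\Big(m_J\,\Delta_J^{2r_J}(e,e)\Big)^{1/r_J}.$$

It plays the role of a leverage score for the interaction operators.

### B. Main Theoretical Results

**Theorem 1 (Main Theorem).** *For each $k\ge2$ there is a constant $C_k$ with the following property. Suppose that Assumption 1 holds and $0<\varepsilon\le1$, and let*

$$t=\exp\big\{C_k(\varepsilon^{-1}\log\log n)^{k^2}\big\}.$$

*Then $\mathcal A$ has a $t$-spanner with at most $t\,n^{1+\varepsilon}$ members. For a finite family of rational vectors, such a spanner can be found in expected polynomial time.*

*Proof.* We proceed in three steps. The first shows that a large partite family has a redundant member, provided that two conditions hold. The second arranges these conditions and bounds the size of separated families. The third converts this bound into a spanner.

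**Step 1.** Let $E$ be a nonempty partite family with a cell structure, and assume the following.

**Condition 1 (Mixing).** For all nonempty $I,J\subseteq[k]$,

$$m_J\ge\frac{|E|}{n},\qquad|\mathcal P_J|\le\frac{\Gamma|E|}{m_J},\qquad\operatorname{tr}\big[(G_IG_J)^L\big]\le\frac{\Gamma|E|}{m_{I\cup J}}.$$

**Condition 2 (Flatness).** There is a nonzero $w\in[0,\infty)^E$ with $\rho_e(w)\le\rho_0$ for all $e\in E$.

Let $Q=Q_{[k]}$ be the projector of the full model for these weights. Proposition A.3 (Appendix A) gives, for every row $e$,

$$\sum_{e'}|Q(e,e')|\le\frac\tau2,\qquad Q(e,e)\le\frac{\tau n}{2|E|}.\tag{4}$$

Suppose that $|E|\ge\tau n$, so that $Q(e,e)\le1/2$. Since $Q$ fixes the columns of $\operatorname{diag}(w)A$, we have $w_ea_e=\sum_{e'}Q(e,e')w_{e'}a_{e'}$. For a row $e$ of maximal weight, this reads

$$a_e=\sum_{e'\ne e}\frac{Q(e,e')}{1-Q(e,e)}\,\frac{w_{e'}}{w_e}\,a_{e'}.$$

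By (4), the coefficients have $\ell_1$-norm at most $\tau$. Hence a $\tau$-separated family that satisfies both conditions has fewer than $\tau n$ members.

**Step 2.** Let $\mathcal S$ be any nonempty $\tau$-separated family of $k$-sparse vectors. Among the members with the same designated columns, choose a basis of their span with maximal volume. By Cramer's rule, it expresses each of them with coefficients of modulus at most $1$. Since $\tau\ge k$, there are at most $k$ such members. Thus $|\mathcal S|\le kn^k\le n^{k+1}$.

Assign each column to one of $k$ groups uniformly at random. A member has its designated columns in distinct groups with probability $k!/k^k\ge\exp(-k)$. Therefore $\mathcal S$ has a partite subfamily $E_0$ with $|E_0|\ge\exp(-k)|\mathcal S|$.

Proposition B.1 (Appendix B) provides $E\subseteq E_0$ that satisfies Condition 1 and has $|E|\ge\frac12|E_0|^{1-\varepsilon/2}$. Proposition B.2 shows that Condition 2 then holds as well. As $E$ is $\tau$-separated, Step 1 gives $|E|<\tau n$. Using $(1-\varepsilon/2)^{-1}\le1+\varepsilon\le 2$, we obtain

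$$|\mathcal S|\le N_0:=\big\lceil4\exp(k)\,\tau^2n^{1+\varepsilon}\big\rceil.\tag{5}$$

**Step 3.** For each set of designated columns, keep only a basis that expresses the corresponding members of $\mathcal A$ with coefficients of modulus at most $2$. Any basis with at least half of the supremal volume will do. For finite families, a suitable basis can be found in polynomial time [4]. This leaves a $2k$-spanner $\mathcal A'$ with at most $n^{k+1}$ members. If $|\mathcal A'|\le2N_0$, we output it.

Otherwise, start from $\mathcal B=\emptyset$. In each round, add to $\mathcal B$ a sample of $2N_0$ independent uniform draws from the members of $\mathcal A'$ that are not yet $\tau$-covered by $\mathcal B$.

In any list of $2N_0+1$ draws, those that are not $\tau$-covered by the rest form a $\tau$-separated family. By (5), there are at most $N_0$ of them. By exchangeability, a fresh draw is therefore left uncovered with probability less than $1/2$. So each round at least halves the expected number of uncovered members.

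After $R=\lceil\log_2n^{k+1}\rceil+1$ rounds, none is left with probability at least $1/2$. In that case $\mathcal B$ is a $2k\tau$-spanner of $\mathcal A$ with at most $2N_0R$ members. By (3), these bounds are at most $t$ and $t\,n^{1+\varepsilon}$ for a suitable $C_k$. Coverage is tested by linear programming, and we restart upon failure. ∎

For graphs the stretch is linear in $1/\varepsilon$, so one may ask whether the exponential dependence in Theorem 1 is an artifact. The next result shows that it is not. The reason is that a row with $k\ge3$ entries can divide an error among its $k-1$ other coordinates.

**Theorem 2 (Necessary Conditions).** *Let $k\ge3$ and $D\ge2$, and let $h\ge1$ be an integer with $(2k^2D)^{2h+1}\le n$. There is a family of at least $nD$ vectors in $\{0,1\}^n$, each with $k$ ones, such that no proper subfamily is a $t$-spanner for any $t<(k-1)^h$.*

*Proof.* We use the deletion method of Erdős [19]. Include each $k$-subset of $[n]$ as an edge independently with probability $q=2nD/\binom nk\le1$. A cycle of length $l\ge2$ consists of $l$ distinct vertices and $l$ distinct edges that join them cyclically. The expected number of such cycles is at most

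$$\Big(nq\tbinom{n-2}{k-2}\Big)^l\le(2k^2D)^l.$$

The sum over $l\le2h+1$ is at most $2n\le nD$. Deleting one edge from each of these cycles yields, for some outcome, a hypergraph with at least $nD$ edges and no cycle of length at most $2h+1$. Our vectors are the indicators $a_e$ of its edges.

Fix an edge $e_0$ and a vertex $v_0\in e_0$. Let $d(v)$ be the distance from $v_0$ in the hypergraph without $e_0$. Set

$$x_v=\big(-1/(k-1)\big)^{d(v)}\ \text{ if }d(v)\le h,\qquad x_v=0\ \text{ otherwise}.$$

The other vertices of $e_0$ have $d(v)>h$, since otherwise $e_0$ would close a short cycle. Hence $\langle a_{e_0},x\rangle=1$.

Now let $e\ne e_0$, and let $i$ be the least value of $d$ on $e$. If $i>h$, then $\langle a_e,x\rangle=0$. If $i\le h$, exactly one vertex of $e$ attains $i$, since two would give a cycle of length at most $2i+1$. The other $k-1$ vertices are at distance $i+1$. Thus $\langle a_e,x\rangle=0$ for $i<h$, and $|\langle a_e,x\rangle|=(k-1)^{-h}$ for $i=h$.

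By (1), a subfamily that omits $e_0$ has stretch at least $(k-1)^h$. ∎

### C. The Size–Stretch Trade-off

Let $t_k(n,\varepsilon)$ be the infimum of the stretches attainable with at most $n^{1+\varepsilon}$ members for all families that satisfy Assumption 1. Let $s_k(n)$ be the infimum of all $s$ such that every such family has an $s$-spanner with at most $sn$ members.

**Corollary 1 (Trade-off).** *Fix $k\ge3$, let $c=1/(k^2+2)$, and let $n$ be sufficiently large. For $(\log n)^{-c}\le\varepsilon\le1/\log\log n$,*

$$\exp\big(1/(3\varepsilon)\big)\le t_k(n,\varepsilon)\le\exp\big(O_k(\varepsilon^{-2k^2})\big).$$

*For fixed $\varepsilon$, we have $t_k(n,\varepsilon)\le\exp(O_{k,\varepsilon}((\log\log n)^{k^2}))$. Moreover,*

$$\exp\big(\tfrac12\sqrt{\log n}\big)\le s_k(n)\le\exp\big((\log n)^{1-c}\big).$$

*Proof.* Apply Theorem 1 with $\varepsilon/2$. For $\varepsilon\ge(\log n)^{-c}$ and large $n$, the resulting $t$ is at most $n^{\varepsilon/2}$, so the size is at most $n^{1+\varepsilon}$. This gives both upper bounds on $t_k$. The choice $\varepsilon=(\log n)^{-c}$ gives the upper bound on $s_k$.

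For the lower bounds, apply Theorem 2 with the largest admissible $h$. The choice $D=2n^\varepsilon$ gives $h=(1-o(1))/(2\varepsilon)$, and $\frac12\log2>\frac13$. The choice $D=2\exp(\frac12\sqrt{\log n})$ gives $h=(1-o(1))\sqrt{\log n}$, and $\log2>\frac12$. ∎

For graphs, the analogue of $s_k(n)$ is $O(\log n)$ [2].

### D. Discussion of the Results

**Remark 1.** Real coefficients are essential in Theorem 1. For $0<\alpha<1/2$, Dotterrer et al. [20] constructed $2$-complexes with $v$ vertices and $v^{2+\alpha}$ triangles in which every nonzero cycle modulo $2$ has at least $v^{2-2\alpha-o(1)}$ triangles. An integer representation of one boundary vector by the others would reduce to such a cycle. Hence integer coefficients force polynomial stretch already for $k=3$.

**Remark 2.** Theorem 2 is not specific to subfamilies. Any two subfamilies of that example are distinguished, by a factor $(k-1)^h$, by the value of $\max_a|\langle a,x\rangle|$ at some $x$. A deterministic data structure that approximates this value within a smaller factor therefore needs at least $2^{nD}$ states.

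**Remark 3.** The cells and weights appear only in the analysis. The algorithm in Step 3 uses sampling and linear programming, and the degree of its running time in the input size does not depend on $k$.

## IV. Applications to Discretization, Core-Sets, and Simplicial Complexes

Throughout this section, $t$ is as in Theorem 1.

### A. Uniform-Norm Discretization and Chebyshev Regression

**Corollary 2.** *Let $f_1,\dots,f_n$ be bounded real functions on a set $\Omega$, at most $k$ of which are nonzero at any point. There are $N\le t\,n^{1+\varepsilon}$ points $\omega_1,\dots,\omega_N$ such that*

$$\sup_\Omega|f|\le t\max_{i\le N}|f(\omega_i)|\qquad\text{for all }f\in\operatorname{span}\{f_1,\dots,f_n\}.$$

*Proof.* Apply Theorem 1 and (1) to the vectors $(f_1(\omega),\dots,f_n(\omega))$, $\omega\in\Omega$. ∎

For finite $\Omega$, this is an $\ell_\infty$ subspace embedding by row selection with distortion $n^{o(1)}$, in place of the general $O(\sqrt n)$ [7]. Appending the response as one more column gives the corresponding core-sets for Chebyshev regression.

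### B. Composable Core-Sets for Determinant Maximization

**Corollary 3.** *Let $\mathcal B_i$ be the spanners of finite families $\mathcal A_i$ given by Theorem 1. For every $r$, the largest $r$-dimensional volume spanned by $r$ members of $\bigcup_i\mathcal B_i$ is at least $t^{-r}$ times the largest volume spanned by $r$ members of $\bigcup_i\mathcal A_i$.*

*Proof.* Volume is a seminorm in each argument. Each vector in turn can therefore be replaced by a member of its spanner, at the loss of a factor $t$. ∎

For $r=n$, the approximation factor for the squared volume is $n^{o(n)}$. For arbitrary vectors, core-sets of polynomial size cannot beat $n^{n-o(n)}$ [6].

### C. Spanners of Simplicial Complexes

**Corollary 4.** *Consider a finite simplicial complex with $n\ge16$ faces of dimension $k-2$ and positive weights on its faces of dimension $k-1$. There is a set of at most $t\,n^{1+\varepsilon}$ of the latter faces such that every real $(k-1)$-chain has the same boundary as a chain supported on this set with at most $t$ times its weighted $\ell_1$-mass.*

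*Proof.* Apply Theorem 1 to the $k$-sparse vectors $\partial\sigma/\operatorname{weight}(\sigma)$, and extend by linearity. ∎

## V. Concluding Remarks

We have shown that sparsity alone yields spanners of almost-linear size and subpolynomial stretch, with no condition on the nonzero entries. We have also shown that the trade-off for graphs fails as soon as three nonzero entries are allowed. Two quantitative gaps remain. We do not know whether the factor $\log\log n$ in Theorem 1 can be removed, which would give constant stretch for fixed $\varepsilon$. Nor do we know whether the exponent $1/2$ in the lower bound on $s_k(n)$ is the true one.

## Appendix A: Analysis of the Full and Reduced Models

Fix the weights $w$. For $K\subseteq[k]$ with $|K|\ge2$, let $I,J$ range over the nonempty proper subsets of $K$. Define the map $Uz=(\Delta_Jz)_J$, and the block matrix $\Phi$ with blocks

$$\Phi_{JI}=-\Delta_J\ \text{ if }I\cup J=K,\qquad\Phi_{JI}=0\ \text{ otherwise}.$$

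**Proposition A.1 (Identity for the Full Model).** *We have $U\Delta_K=\Phi U$. Consequently, for every integer $r\ge1$,*

$$\operatorname{tr}\big[\Delta_K^{2r}\big]\le\Big(8^k\max_{I\cup J=K}\|\Delta_J\Delta_I\|_{(r)}\Big)^r.\tag{6}$$

*Proof.* Fix $J$. For $J\subseteq H\subseteq K$, let $F(H)$ be the sum of $\Delta_J\Delta_{I'}$ over all $I'\subseteq H$ with $I'\cup J=H$. Since the range of $\Delta_J$ lies in $V_H$, (2) gives

$$\sum_{J\subseteq H'\subseteq H}F(H')=\Delta_JQ_H=\Delta_J.$$

By induction on $H$, we get $F(H)=0$ whenever $H\ne J$. Isolating the term $I'=K$ in $F(K)=0$ yields

$$\Delta_J\Delta_K=-\sum_{I\subsetneq K:\ I\cup J=K}\Delta_J\Delta_I,$$

which is the first claim.

The map $U$ is injective on $V_K$, because $\Delta_{\{j\}}=Q_{\{j\}}$ and $V_K=\sum_{j\in K}V_{\{j\}}$. Thus the restriction of $\Delta_K$ to $V_K$ is similar to the restriction of $\Phi$ to an invariant subspace. Since $\Delta_K$ vanishes on $V_K^\perp$, its nonzero eigenvalues are eigenvalues of $\Phi$, counted with multiplicity.

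Weyl's inequality [21] states that $\sum_i|\lambda_i(M)|^r\le\|M\|_{(r)}^r$ for any square matrix $M$. Hence $\operatorname{tr}[\Delta_K^{2r}]\le\|\Phi^2\|_{(r)}^r$. Finally, $\Phi^2$ is a sum of at most $8^k$ matrices, each with a single nonzero block $\Delta_J\Delta_I$ where $I\cup J=K$. ∎

**Proposition A.2 (Improvement of the Scores).** *Suppose that Condition 1 holds, that $\rho\ge\rho_0$, and that $\rho_e(w)\le\rho$ for all $e$. Then at most $\rho^{-1/8}|E|$ rows have $\rho_e(w)\ge\sqrt\rho$.*

*Proof.* We claim that for every nonempty $K$, with $r=r_K$,

$$\operatorname{tr}\big[\Delta_K^{2r}\big]\le2^{8kr}\kappa,\qquad\text{where }\kappa:=\rho^{r/4}\,\Gamma|E|/m_K.\tag{7}$$

If $|K|=1$, the left side is $\dim V_K\le|\mathcal P_K|$, and (7) follows from Condition 1.

Let $|K|\ge2$ and $r'=r/(16L)$, so that $r_J\le r'$ for $J\subsetneq K$. For $0<\eta\le1$, let $\Delta_{J,\eta}$ be the part of the spectral decomposition of $\Delta_J$ with eigenvalues $|\lambda|>\eta$. It is block diagonal, and these eigenvalues satisfy $|\lambda|\le(\lambda/\eta)^{2r_J}$. The Cauchy–Schwarz inequality and the bound on the scores then give

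$$|\Delta_{J,\eta}(e,e')|\le(\rho/\eta^2)^{r'}\,G_J(e,e').$$

Take proper subsets $I,J$ with $I\cup J=K$, and let $Z=\Delta_{J,\eta}\Delta_{I,\eta}$. By entrywise comparison and Condition 1,

$$\operatorname{tr}\big[(ZZ^\top)^L\big]\le(\rho/\eta^2)^{4Lr'}\operatorname{tr}\big[(G_JG_I)^L\big]\le\eta^{-r/2}\kappa.$$

So $Z$ has at most $\eta^{-2L-r/2}\kappa\le\eta^{1-r}\kappa$ singular values above $\eta$, where we used $r\ge16L$.

Moreover, $\|\Delta_J\Delta_I-Z\|\le2^{k+1}\eta$. With $b=4^{k+1}$, the matrix $\Delta_J\Delta_I$ therefore has at most $\eta^{1-r}\kappa$ singular values above $b\eta$, and none above $b$. Summing over $\eta=2^{-i}$ gives

$$\|\Delta_J\Delta_I\|_{(r)}^r\le\sum_{i\ge1}(2b\,2^{-i})^r\,2^{i(r-1)}\kappa=(2b)^r\kappa.$$

Since $8^k\cdot2b\le2^{8k}$, inequality (6) proves (7).

By (7) and Markov's inequality, the number of rows with $m_K\Delta_K^{2r}(e,e)\ge\rho^{r/2}$ is at most

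$$(2^{8k}\rho^{-1/4})^r\,\Gamma|E|\le2^{8k}\rho^{-1/4}\,\Gamma|E|,$$

because $2^{8k}\rho^{-1/4}\le1$. Summing over $K$ and using $2^{9k}\Gamma\le\rho^{1/8}$ completes the proof. ∎

**Proposition A.3 (Entries of the Full Projector).** *Under Conditions 1 and 2, the bounds (4) hold.*

*Proof.* Consider the submultiplicative norm

$$\|M\|_*:=\max\Big\{\max_e\sum_{e'}|M(e,e')|,\ \ \frac{|E|}{n}\max_{e,e'}|M(e,e')|\Big\}.$$

Let $K$ be nonempty and $r=r_K$. The matrix $\Delta_K^{2r}$ is positive semidefinite, and its diagonal entries are at most $\rho_0^r/m_K$. The same bound thus holds for the moduli of all its entries. Its blocks have size at most $m_K$, and $m_K\ge|E|/n$. Hence $\|\Delta_K^{2r}\|_*\le\rho_0^r$.

Put $S_1=\rho_0$ and $S_j=S_{j-1}^{3(16L)^{j-1}}$. We show by induction that $\|\Delta_K\|_*\le S_{|K|}$. For $|K|=1$ this holds because $\Delta_K=\Delta_K^2$.

Let $|K|\ge2$ and $S=S_{|K|-1}$. For $i\ge1$ we have $\Delta_K^i=Q_K\Delta_K^i$. Expanding $Q_K$ by (2) and telescoping gives

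$$\Delta_K=\Delta_K^{2r}+\sum_{i=1}^{2r-1}\sum_{J\subsetneq K}\Delta_J\Delta_K^i.$$

By Proposition A.1, $\Delta_J\Delta_K^i$ is the $J$th block of $\Phi^iU$. The inner sum is therefore a signed sum of at most $2^{k(i+1)}$ products, each of $i+1$ interaction operators of proper subsets of $K$. Since $S\ge\rho_0\ge2^{72k}$,

$$\|\Delta_K\|_*\le\rho_0^r+2(2^kS)^{2r}\le S^{3r}=S_{|K|}.$$

By (2), $\|Q_{[k]}\|_*\le2^kS_k=\tau/2$, which implies (4). ∎

## Appendix B: Verification of Conditions 1 and 2

**Proposition B.1 (Verifying the Mixing Condition).** *Every partite family $E_0$ with $1\le|E_0|\le n^{k+1}$ has a subfamily $E$ with $|E|\ge\frac12|E_0|^{1-\varepsilon/2}$ and a cell structure on $E$ that satisfies Condition 1.*

*Proof.* We choose an extremal subfamily, delete its poorly expanding parts, and then bound the traces.

*Choice of the cells.* For nonempty $F\subseteq E_0$, let $m_J(F)$ be the size of the largest connected component of $F$ under $J$-adjacency. Choose $E^*$ to maximize

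$$|F|\prod_{J\ne\emptyset}m_J(F)^{-2\gamma}.$$

Comparison with $F=E_0$ gives $|E^*|\ge|E_0|^{1-\varepsilon/2}$. Let the $J$-cells be the $J$-components of $E^*$, and put $m_J=m_J(E^*)$. Since there are only $n$ columns, $m_J\ge|E^*|/n$. No $m_J(F)$ increases when $F$ shrinks, so maximality implies

$$|F|\le\big(m_K(F)/m_K\big)^{2\gamma}\,|E^*|\qquad\text{for all nonempty }F\subseteq E^*\text{ and }K\subseteq[k].\tag{8}$$

The cells and the numbers $m_J$ remain fixed from now on.

*Deletion of rows.* First delete every $J$-cell with fewer than $m_J/\Lambda$ rows, for all $J$. By (8), this removes at most $2^k\Lambda^{-2\gamma}|E^*|\le|E^*|/4$ rows.

Next, consider a family $\mathcal X$ of $I$-cells and a family $\mathcal Y$ of $J$-cells, and let $K=I\cup J$. Their *core* is the set of surviving rows that lie both in a cell of $\mathcal X$ and in a cell of $\mathcal Y$. For $\beta\in\{2^{-i}/\Lambda:i\ge0\}$, call the pair a *trap* of type $(I,J,\beta)$ if

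$$m_I|\mathcal X|\le\beta m_K,\qquad m_J|\mathcal Y|\le\beta m_K,\qquad|\text{core}|>\beta^{1+\gamma}m_K.$$

As long as a trap exists, record its core and delete all rows in the cells of $\mathcal X$ and $\mathcal Y$. This removes at most $2\beta m_K\le2\beta^{-\gamma}|\text{core}|$ rows.

Fix a type. Every row that is $K$-adjacent to a recorded core is deleted along with it. So the cores of this type are disjoint and mutually nonadjacent, and each has at most $\beta m_K$ rows. By (8), their union has at most $\beta^{2\gamma}|E^*|$ rows. Traps of this type thus remove at most $2\beta^\gamma|E^*|$ rows. Since $1-2^{-\gamma}\ge\gamma/2$, the total over all types is at most

$$4^{k+1}\gamma^{-1}\Lambda^{-\gamma}|E^*|=|E^*|/4.$$

Let $E$ be the set of surviving rows, and let $\mathcal P_J$ be the restriction of the $J$-cells to $E$. Then $|E|\ge|E^*|/2$ and

$$|\mathcal P_J|\le2\Lambda|E|/m_J.\tag{9}$$

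This proves the first two parts of Condition 1. Furthermore, whenever $m_I|\mathcal X|\le s$ and $m_J|\mathcal Y|\le s$ with $s>0$,

$$|\text{core}|\le2s\,(\Lambda s/m_K)^\gamma.\tag{10}$$

This is trivial if $s>m_K/\Lambda$. Otherwise it follows from the absence of traps at the level $\beta$ with $s\le\beta m_K<2s$.

*The trace bound.* Give each cell of $\mathcal P_I$ mass $m_I$ and each cell of $\mathcal P_J$ mass $m_J$. Let $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to these measures. Define

$$(Pg)(Y)=\frac1{m_J}\sum_{X\in\mathcal P_I}|X\cap Y|\,g(X),\qquad Y\in\mathcal P_J.$$

The adjoint $P^*$ has the same form with $I$ and $J$ exchanged. Both are contractions on $L^1$ and $L^\infty$, hence on $L^2$. Also, $\operatorname{tr}[(G_IG_J)^L]=\operatorname{tr}[(P^*P)^L]$.

Let $g\ge0$ satisfy $\|g\|_1\le1$ and $\|g\|_2^2=H>0$, and put $g'=Pg$. By Markov's inequality, each of the sets $\{g>H\sigma\}$ and $\{g'>H\sigma\}$ has mass at most $\phi(\sigma)/H$, where $\phi(\sigma)=\min\{\sigma^{-1},\sigma^{-2}\}$.

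Write $\|g'\|_2^2=\sum_{X,Y}|X\cap Y|\,g(X)g'(Y)$ as a double integral over these level sets. If the two levels are $\sigma\le\sigma'$, in either order, the corresponding core has size at most $\phi(\sigma')/H$. It also satisfies (10) with $s=\phi(\sigma)/H$. The geometric mean of these two bounds, with weights $2/3$ and $1/3$, gives

$$\|g'\|_2^2\le2^{4/3}H\Big(\frac{\Lambda}{Hm_K}\Big)^{\gamma/3}\int_0^\infty\phi(\sigma)^{(1+\gamma)/3}\int_\sigma^\infty\phi(\sigma')^{2/3}\,d\sigma'\,d\sigma.$$

The inner integral is at most $6$ for $\sigma\le1$, and equals $3\sigma^{-1/3}$ for $\sigma\ge1$. The double integral is therefore at most $18+9/(2\gamma)\le23/\gamma$. Since $2^{4/3}\cdot23/\gamma\le\Lambda^\gamma$, we obtain

$$\frac{m_K\|Pg\|_2^2}{\Lambda^4}\le\Big(\frac{m_K\|g\|_2^2}{\Lambda^4}\Big)^{1-\gamma/3},\tag{11}$$

and the same holds for $P^*$.

For $X\in\mathcal P_I$, start from $\mathbf 1_X/m_I$ and apply $P$ and $P^*$ alternately, $L$ times in total. Call the result $g_X$. The initial value of the ratio in (11) is at most $n^{k+1}$. By the choice of $L$, we get $\|g_X\|_2^2\le3\Lambda^4/m_K$. Together with (9), this gives

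$$\operatorname{tr}\big[(P^*P)^L\big]=\sum_{X\in\mathcal P_I}m_I\|g_X\|_2^2\le\frac{6\Lambda^5|E|}{m_K}\le\frac{\Gamma|E|}{m_K}.\qquad∎$$

**Proposition B.2 (Verifying the Flatness Condition).** *Condition 1 implies Condition 2.*

*Proof.* All scores are at most $\bar\rho=4^k\max_Jm_J$. They are continuous on the set of strictly positive weights, since the ranks of the projectors are constant there. For each integer $M\ge1$, Brouwer's theorem therefore gives $x^{(M)}\in[1,\bar\rho]^E$ such that

$$x_e^{(M)}=\max\{1,\rho_e(w^{(M)})\},\qquad\text{where }w_e^{(M)}=\big(x_e^{(M)}\big)^{-M}.$$

Pass to a subsequence along which $x^{(M)}\to x$.

Fix $\rho\ge\rho_0$, and suppose that $F=\{e:x_e<\rho\}$ is nonempty. Let $\tilde w^{(M)}$ equal $w^{(M)}$ on $F$ and vanish elsewhere. The ratio of the largest weight outside $F$ to the smallest weight in $F$ tends to zero. The projectors for $\tilde w^{(M)}$ have ranges supported on $F$. Applying Lemma C.1 to each factor in $\Delta_J^{2r_J}\mathbf 1_e$ thus shows that

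$$\rho_e(\tilde w^{(M)})-\rho_e(w^{(M)})\to0\qquad\text{for }e\in F.$$

The rows outside $F$ have score zero under $\tilde w^{(M)}$.

Hence, for large $M$, all scores under $\tilde w^{(M)}$ are at most $\rho$. Moreover, every row with $\sqrt\rho<x_e<\rho$ has score at least $\sqrt\rho$. Proposition A.2 yields

$$\big|\{e:\sqrt\rho<x_e<\rho\}\big|\le\rho^{-1/8}|E|,$$

and this bound is trivial if $F$ is empty.

The intervals $(\sqrt\rho,\rho)$ with $\rho=2^i\rho_0$, $i\ge0$, cover $(\sqrt{\rho_0},\infty)$. So at most $13\rho_0^{-1/8}|E|<|E|$ rows have $x_e>\sqrt{\rho_0}$. In particular, $F$ is nonempty for $\rho=\rho_0$. For that choice and large $M$, the weights $\tilde w^{(M)}$ satisfy Condition 2. ∎

## Appendix C: A Technical Lemma

**Lemma C.1 (Separation of Scales).** *Let $C$ be a matrix with rows indexed by $E$, and let $\emptyset\ne F\subsetneq E$. For positive weights $w$, let $\tilde w$ equal $w$ on $F$ and vanish elsewhere. Let $Q$ and $\tilde Q$ be the orthogonal projectors onto the column spaces of $\operatorname{diag}(w)C$ and $\operatorname{diag}(\tilde w)C$. There is a constant $c$, depending only on $C$ and $F$, such that every $z$ supported on $F$ satisfies*

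$$\|Qz-\tilde Qz\|\le c\,\frac{\max_{e\notin F}w_e}{\min_{e\in F}w_e}\,\|z\|.$$

*Proof.* Let $C_F$ and $C_{F^c}$ be the submatrices formed by the rows in $F$ and outside $F$. There is a constant $c$ with $\|C_{F^c}u\|\le c\|C_Fu\|$ for all $u$ in the row space of $C_F$. Write $z_1=\tilde Qz=\operatorname{diag}(\tilde w)Cu$ with such a $u$.

The vector $z-z_1$ is supported on $F$ and is orthogonal to the columns of $\operatorname{diag}(\tilde w)C$. It is therefore orthogonal to those of $\operatorname{diag}(w)C$, so that $Qz=Qz_1$. Consequently,

$$\|Qz-z_1\|\le\|\operatorname{diag}(w)Cu-z_1\|\le\Big(\max_{e\notin F}w_e\Big)\,c\,\|C_Fu\|.$$

The claim follows from $\|C_Fu\|\le\|z_1\|/\min_{e\in F}w_e$ and $\|z_1\|\le\|z\|$. ∎
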